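\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sL}{\mathscr{L}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{A periodicity theorem and the Rokhlin lemma for free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite subset $F$ of a countable group is a Rokhlin set if every free probability-preserving action can be filled, up to arbitrarily small measure, by a tower of shape $F$. Ornstein and Weiss showed that the Rokhlin sets of an amenable group are its tiles. We determine the Rokhlin sets of a free group: they are the tiles that lie in a coset of a cyclic subgroup.

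This follows from a theorem on linear equations. In an action of a free group which obeys Bowen's entropy inequality, a finite-valued function whose translates are linearly dependent is a sum of independent functions, each fixed by a nontrivial element of the group.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a nonempty finite subset of a countable group $G$. In a measure-preserving action of $G$ on a standard probability space, an \emph{$(F,\epsilon)$-tower} is a family of disjoint measurable sets $(gB : g \in F)$ whose union has measure at least $1-\epsilon$. One calls $F$ a \emph{Rokhlin set} if every essentially free action has an $(F,\epsilon)$-tower for every $\epsilon > 0$, and a \emph{tile} if $G$ is a disjoint union of translates $Fc$. Intervals in $\ZZ$ are Rokhlin sets by the classical Rokhlin lemma, and boxes in $\ZZ^d$ are Rokhlin sets by Conze \cite{Conze} and Katznelson--Weiss \cite{KW}. In 1980, Ornstein and Weiss \cite{OW} proved that the Rokhlin sets of an amenable group are exactly its tiles. Their work left open the problem of finding the Rokhlin sets of nonamenable groups, beginning with the free group on two generators.

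We solve this problem for all free groups. \emph{A finite subset of a free group is a Rokhlin set if and only if it is a tile contained in a coset of a cyclic subgroup} (Corollary \ref{main}). Thus a free group has no Rokhlin lemma beyond the ones it inherits from $\ZZ$. For every other shape, towers miss a definite proportion of the Bernoulli shift, and also of a large random permutation action. The proportion comes from a compactness argument and is not explicit. The main step is Theorem \ref{period}, which describes the finite-valued solutions of an arbitrary nontrivial convolution equation in any action obeying Bowen's entropy inequality \cite{Bowen1, Bowen2}.

Free groups have many tiles, since every left transversal of a finite-index subgroup is one. Individual tiles can be excluded by two familiar tests. One is spectral, and applies when $\sum_{g \in F} g$ is bounded below on $\ell^2$. The other is the entropy inequality itself, which has been developed for processes on trees in \cite{BS1, BGH}; we recall below how it excludes $\{1,a,b\}$. The closest general result known to us is due to Backhausz and Szegedy \cite{BS2}, who use entropy inequalities to prove that almost eigenvectors of random regular graphs are Gaussian. Their theorem concerns the adjacency operator. A classification of Rokhlin sets must deal with the operators $\sum_{g \in F} g$ for all $F$, and some of these do have finite-valued null vectors. Our description of the null vectors resembles the decomposition theorem of Kari and Szabados \cite{KS} for $\ZZ^d$, whose proof relies on commutativity.

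\section{Entropy and Periodicity}

Let $\Gamma$ be a free group with a nonempty finite basis $S$. An \emph{action} will be a measure-preserving action of $\Gamma$, not necessarily free, on a standard probability space $(X,\mu)$, possibly with atoms. Null sets are ignored. The group acts on functions by $(gu)(x) = u(g^{-1}x)$. A function $X \to \CC$ is \emph{simple} if it is measurable and takes finitely many values.

All partitions are finite and measurable. We write $H(\alpha)$ for Shannon entropy and
$$I(\alpha;\beta) = H(\alpha) + H(\beta) - H(\alpha \vee \beta)$$
for mutual information. Their conditional versions, given a $\sigma$-algebra $\sF$, are $H(\alpha \mid \sF)$ and $I(\alpha;\beta \mid \sF)$.

\subsection{The entropy inequality}

For a partition $\alpha$, put
$$\Delta(\alpha) = H(\alpha) - \sum_{s \in S} I(\alpha; s\alpha).$$
This is the quantity from which Bowen \cite{Bowen1} builds the $f$-invariant. We say that an action \emph{obeys the entropy inequality} if $\Delta(\alpha) \geq 0$ for every partition $\alpha$. By continuity, it suffices to check this on partitions whose cells belong to a dense algebra of sets.

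For example, suppose that $S = \{a,b\}$ and that $\alpha = \{B, aB, bB\}$ is a partition of $X$. Then $sB$ is a cell of both $\alpha$ and $s\alpha$, for $s = a,b$. Hence
$$\Delta(\alpha) \leq \log 3 - 2H(\tfrac13,\tfrac23) = \tfrac43 \log 2 - \log 3 < 0.$$

The next two propositions are known, and go back to Bowen \cite{Bowen2}. We include their short proofs. The \emph{random action on $n$ points} is obtained by letting the elements of $S$ act on $\{1,\ldots,n\}$, with its uniform measure, by independent uniformly random permutations.

\begin{proposition}
\label{random}
Fix $q \geq 1$ and $\epsilon > 0$. With probability tending to $1$ as $n \to \infty$, every partition $\alpha$ of the random action on $n$ points into at most $q$ cells satisfies $\Delta(\alpha) \geq -\epsilon$.
\end{proposition}
\begin{proof}
There are $n!/\prod_i n_i!$ ordered partitions $(A_1,\ldots,A_q)$ with given sizes $|A_i| = n_i$. For each of them, and each table $(n_{ij})$ with row and column sums $(n_i)$, a uniform permutation $s$ satisfies $|A_i \cap sA_j| = n_{ij}$ for all $i,j$ with probability
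$$\frac{\prod_i (n_i!)^2}{n! \prod_{i,j} n_{ij}!}.$$
Prescribe the sizes, and one table for each $s \in S$. These data determine the value of $\Delta$. By Stirling's formula, the expected number of partitions realizing them is $\exp(n\Delta + O(\log n))$, uniformly in the data. There are only polynomially many choices of data, so the expected number of partitions with $\Delta < -\epsilon$ tends to zero.
\end{proof}

\begin{proposition}
\label{bernoulli}
The Bernoulli shift $[0,1]^\Gamma$ obeys the entropy inequality.
\end{proposition}
\begin{proof}
We may assume that $\alpha$ depends on finitely many coordinates. Give the points of the random action independent uniform labels $\xi_1,\ldots,\xi_n \in [0,1]$. Let $\alpha_n$ be the pullback of $\alpha$ under the equivariant map $i \mapsto (\xi_{g^{-1}i})_{g \in \Gamma}$.

A fixed $g \neq 1$ fixes a given point with probability $O(1/n)$, as one sees by revealing the trajectory of the point one letter at a time. So the expected measure of each cell of $\alpha_n \vee s\alpha_n$, given the permutations, converges in probability to the measure of the corresponding cell of $\alpha \vee s\alpha$. Its variance, given the permutations, is $O(1/n)$, since each label affects boundedly many points. Therefore $\Delta(\alpha_n) \to \Delta(\alpha)$ in probability. Proposition \ref{random} gives $\Delta(\alpha) \geq 0$.
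\end{proof}

\subsection{Slopes}

We will compare entropy with a notion of size on two occasions, once for finite sets and once for vector spaces. The following setting covers both.

Let $\sL$ be a lattice with least element $0$, on which $\Gamma$ acts by automorphisms. For $V \in \sL$ and $s \in S$, write $V_s = V \wedge sV$. One may picture $V$ as sitting at the vertex of a bouquet of circles, and $V_s$ on the circle labelled $s$. Let $m, h \colon \sL \to [0,\infty)$ be $\Gamma$-invariant functions, each vanishing at $0$ and nowhere else. We require the following for all $U,V \in \sL$.
\begin{itemize}
\item[(L1)] $m$ is strictly increasing, and $m(U \vee V) + m(U \wedge V) = m(U) + m(V)$.
\item[(L2)] $h(U \vee V) + h(U \wedge V) \leq h(U) + h(V)$.
\item[(L3)] $m$ and $h$ take finitely many values on the interval $[0,V]$.
\item[(L4)] $\sum_{s \in S} h(V_s) \leq h(V)$.
\end{itemize}
The \emph{deficiency} of $V$ is
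$$\delta(V) = m(V) - \sum_{s \in S} m(V_s).$$
For vector spaces with $m = \dim$, this is the Euler characteristic of a sheaf on a graph, as in Friedman \cite{Friedman}. If $V \neq 0$, define its \emph{least slope} by
$$t(V) = \min \{ h(U)/m(U) : 0 \neq U \leq V \} > 0.$$
An element $U \leq V$ is \emph{tight} in $V$ if $h(U) = t(V)\, m(U)$. In particular, $0$ is tight.

The next proof uses a filtration by slopes, in the manner of Harder--Narasimhan \cite{HN}. For submodular set functions, see Fujishige \cite{Fujishige}.

\begin{proposition}
\label{slopes}
Suppose that $V \neq 0$ and $\delta(V) \leq 0$. The tight elements of $V$ form a sublattice, with a largest element $W \neq 0$. Moreover $\delta(W) = 0$, and $W_s$ is tight in $V$ for every $s \in S$.
\end{proposition}
\begin{proof}
For $\tau \geq 0$, the function $\Phi_\tau = h - \tau m$ is submodular. So for any $U \in \sL$, its minimizers on $[0,U]$ form a sublattice. By (L1) and (L3) there is a largest minimizer, which we call $U^\tau$. Clearly $(gU)^\tau = gU^\tau$ for $g \in \Gamma$.

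If $Y \leq U$, then $\Phi_\tau(Y^\tau \wedge U^\tau) \geq \Phi_\tau(Y^\tau)$. Submodularity gives $\Phi_\tau(Y^\tau \vee U^\tau) \leq \Phi_\tau(U^\tau)$, and so $Y^\tau \leq U^\tau$. Applying this to $U_s \leq U$ and to $U_s \leq sU$, we obtain
\begin{equation}
\label{functorial}
(U_s)^\tau \leq (U^\tau)_s.
\end{equation}

The function $\tau \mapsto \Phi_\tau(U^\tau)$ is a minimum of finitely many affine functions. Its right derivative is $-m(U^\tau)$, and $\tau \mapsto U^\tau$ is a right-continuous step function. We have $U^\tau = 0$ for small $\tau$, and $U^\tau = U$ for large $\tau$. Thus $\Phi_\tau(U^\tau) + \tau m(U)$ rises from $0$ to $h(U)$, and
$$h(U) = \int_0^\infty \big( m(U) - m(U^\tau) \big) \, d\tau.$$
Insert this formula, for $U$ and for each $U_s$, into (L4). Using \eqref{functorial}, we get
\begin{equation}
\label{integral}
0 \leq h(U) - \sum_{s \in S} h(U_s) \leq \int_0^\infty \big( \delta(U) - \delta(U^\tau) \big) \, d\tau.
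\end{equation}

First choose $U$ to minimize $\delta$ on $[0,V]$, as (L3) permits. The integrand in \eqref{integral} is then nowhere positive, and it equals $\delta(U)$ for small $\tau$. Hence $\delta(U) \geq 0$. So $\delta$ is nonnegative on $[0,V]$, and $\delta(V) = 0$.

Next take $U = V$ in \eqref{integral}. We find that $\delta(V^\tau) = 0$ for almost every $\tau$, and so for every $\tau$ by right-continuity. Put $t = t(V)$. The tight elements are exactly the minimizers of $\Phi_t$ on $[0,V]$. So they form a sublattice whose largest element is $W = V^t \neq 0$, and $\delta(W) = 0$. Finally,
$$h(W) \geq \sum_{s \in S} h(W_s) \geq \sum_{s \in S} t\, m(W_s) = t\, m(W) = h(W).$$
Equality holds throughout, so every $W_s$ is tight.
\end{proof}

\begin{proposition}
\label{cycle}
Suppose that $V \neq 0$ and $\delta(V) \leq 0$, and that the lattice of tight elements of $V$ is distributive. Then some nonzero tight element is fixed by a nontrivial element of $\Gamma$.
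\end{proposition}
\begin{proof}
The lattice of tight elements has finite length, by (L1) and (L3). Being distributive, it is finite. Each of its nonzero join-irreducible elements $J$ covers a unique tight element $J_*$. Define $\wt(J) = m(J) - m(J_*) > 0$.

By Birkhoff's representation theorem \cite{Gratzer}, tight elements correspond to downward closed sets of join-irreducibles. Adjoining one element $J$ to such a set replaces the tight element $U$ by $U \vee J$, where $U \wedge J = J_*$. This increases $m$ by $\wt(J)$. Therefore
\begin{equation}
\label{weights}
m(U) = \sum_{J \leq U} \wt(J) \quad \text{for every tight } U.
\end{equation}

Let $W$ be as in Proposition \ref{slopes}, and suppose that $J \leq W_s$ is join-irreducible. Then $s^{-1}J \leq W$. Since $h$ and $m$ are invariant, $s^{-1}$ carries the tight elements below $J$ bijectively to the tight elements below $s^{-1}J$. So $s^{-1}J$ is join-irreducible and has the same weight as $J$. Form a finite graph whose vertices are the join-irreducibles, with an edge labelled $s$ from $s^{-1}J$ to $J$ whenever $J \leq W_s$. Give each edge the common weight of its endpoints.

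By \eqref{weights}, the vertices have total weight $m(W)$ and the edges have total weight $\sum_s m(W_s)$. These totals agree, because $\delta(W) = 0$. Weights are positive and constant on each component, so some component has at least as many edges as vertices. It therefore contains a cycle. A vertex has at most one incoming and one outgoing edge with any given label. Hence the cycle spells a nonempty reduced word, and this word fixes the vertex at which the cycle starts.
\end{proof}

\subsection{The periodic factor}

Let $\sC$ be the set of maximal cyclic subgroups of $\Gamma$, with $\Gamma$ acting by conjugation. Each nontrivial element of $\Gamma$ lies in exactly one member of $\sC$, and each member is its own normalizer. If $w \neq 1$ preserves a finite subset of $\sC$, then a nontrivial power of $w$ lies in all members of that subset. Consequently,
\begin{equation}
\label{freeaction}
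\Gamma \text{ acts freely on the finite subsets of } \sC \text{ with at least two elements.}
\end{equation}

Fix an action of $\Gamma$ on $(X,\mu)$. For $C \in \sC$, let $\sP_C$ be the $\sigma$-algebra generated by the measurable sets with finite $C$-orbit. Then $g\sP_C = \sP_{gCg^{-1}}$. The invariant $\sigma$-algebra
$$\sP = \bigvee_{C \in \sC} \sP_C$$
will be called the \emph{periodic factor}. Any measurable function fixed by a nontrivial element of $\Gamma$ is $\sP$-measurable.

We approximate $\sP$ by partitions as follows. For one $C$ in each conjugacy class, choose partitions $\alpha_{C,1} \leq \alpha_{C,2} \leq \cdots$ which together generate $\sP_C$, and whose cells are permuted by $C$. This is possible because the measure algebra is separable. Extend the choice to all of $\sC$ by setting $\alpha_{gCg^{-1},n} = g\alpha_{C,n}$.

Each conjugacy class $O \subset \sC$ is the vertex set of a Schreier graph, with an edge from $C$ to $sCs^{-1}$ for every $s \in S$. This graph is connected and its fundamental group is infinite cyclic, so it has exactly one cycle. Choose finite sets $A_1 \subset A_2 \subset \cdots$ with union $\sC$, such that every nonempty intersection $A_n \cap O$ spans a connected subgraph containing the cycle. Such a subgraph has as many edges as vertices. Thus, for all $n$ and $O$,
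\begin{equation}
\label{core}
\sum_{s \in S} |A_n \cap sA_n \cap O| = |A_n \cap O|.
\end{equation}

\begin{proposition}
\label{independent}
If the action obeys the entropy inequality, then the $\sigma$-algebras $\sP_C$, for $C \in \sC$, are jointly independent.
\end{proposition}
\begin{proof}
It suffices to show, for each $n$, that the partitions $\alpha_{C,n}$ with $C \in A_n$ are independent. Let $\Omega$ be the invariant set of those $C \in \sC$ for which $H(\alpha_{C,n}) > 0$. Let $\sL$ be the lattice of finite subsets of $\Omega$. For $A \in \sL$, put
$$\alpha_A = \bigvee_{C \in A} \alpha_{C,n}, \qquad h(A) = H(\alpha_A), \qquad m(A) = \sum_{C \in A} H(\alpha_{C,n}).$$
Axioms (L1) and (L3) are clear, and (L2) is the submodularity of entropy. The partition $\alpha_{A \cap sA}$ is coarser than both $\alpha_A$ and $s\alpha_A$, so $h(A \cap sA) \leq I(\alpha_A; s\alpha_A)$. Hence (L4) follows from $\Delta(\alpha_A) \geq 0$.

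Take $V = A_n \cap \Omega$, which we may assume to be nonempty. By \eqref{core}, $\delta(V) = 0$. Every lattice of sets is distributive, so Proposition \ref{cycle} provides a nonempty tight set with nontrivial stabilizer. By \eqref{freeaction}, this set is a singleton. Since $h = m$ on singletons, $t(V) = 1$. Therefore $h(V) \geq m(V)$, which means that the partitions are independent.
\end{proof}

\begin{proposition}
\label{relative}
If the action obeys the entropy inequality, then for every partition $\alpha$,
$$\sum_{s \in S} I(\alpha; s\alpha \mid \sP) \leq H(\alpha \mid \sP).$$
\end{proposition}
\begin{proof}
Define
$$\beta_n = \bigvee_{C \in A_n} \alpha_{C,n}, \qquad \beta_{n,s} = \bigvee_{C \in A_n \cap sA_n} \alpha_{C,n}.$$
Proposition \ref{independent} and \eqref{core} give $\sum_s H(\beta_{n,s}) = H(\beta_n)$. Since $\beta_{n,s}$ is coarser than both $\beta_n$ and $s\beta_n$,
\begin{align*}
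I(\alpha \vee \beta_n;\, s\alpha \vee s\beta_n) &= H(\beta_{n,s}) + I(\alpha \vee \beta_n;\, s\alpha \vee s\beta_n \mid \beta_{n,s}) \\
&\geq H(\beta_{n,s}) + I(\alpha; s\alpha \mid \beta_{n,s}).
\end{align*}
Sum over $s$, use $\Delta(\alpha \vee \beta_n) \geq 0$, and subtract $H(\beta_n)$. The result is
$$\sum_{s \in S} I(\alpha; s\alpha \mid \beta_{n,s}) \leq H(\alpha \mid \beta_n).$$
As $n \to \infty$, the partitions $\beta_n$ increase to $\sP$, and so do the partitions $\beta_{n,s}$ for each $s$. Martingale convergence completes the proof.
\end{proof}

\subsection{Simple functions}

If $\sF$ is an invariant $\sigma$-algebra, let $Q(\sF)$ be the space of all simple functions modulo the $\sF$-measurable simple functions. It is a left module over the group algebra $\CC\Gamma$.

\begin{proposition}
\label{finiteorder}
If $w \in \Gamma$ preserves a finite-dimensional subspace $J \subset Q(\sF)$, then $w$ acts on $J$ with finite order.
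\end{proposition}
\begin{proof}
Lift a basis of $J$ to simple functions, and assemble them into a map $v \colon X \to \CC^k$. Then $wv = Lv + z$, where $L \in GL_k(\CC)$ and $z$ is finite-valued and $\sF$-measurable.

Let $D(v) \subset \CC^k$ be the finite set of differences $a - b$ for which the conditional probabilities $\mu(v = a \mid \sF)$ and $\mu(v = b \mid \sF)$ are simultaneously positive on a set of positive measure. Applying $w$ does not change this set, and neither does adding a finite-valued $\sF$-measurable function. Therefore
$$D(v) = D(wv) = D(Lv) = L\,D(v).$$
If a linear functional $\lambda$ vanishes on $D(v)$, then the conditional law of $\lambda \circ v$ given $\sF$ is almost surely a point mass. Then $\lambda \circ v$ is $\sF$-measurable, and so $\lambda = 0$. Thus $L$ permutes a finite spanning set of $\CC^k$, and has finite order.
\end{proof}

\begin{proposition}
\label{torsionfree}
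If the action obeys the entropy inequality, then every nonzero element of $\CC\Gamma$ acts injectively on $Q(\sP)$.
\end{proposition}
\begin{proof}
Let $\sL$ be the lattice of finite-dimensional subspaces of $Q(\sP)$. For $U \in \sL$, let $\alpha_U$ be the partition generated by lifts of a basis of $U$. The $\sigma$-algebra $\alpha_U \vee \sP$ depends only on $U$. Put
$$m(U) = \dim U, \qquad h(U) = H(\alpha_U \mid \sP).$$
Both functions are invariant and vanish only at $0$, and (L1) is clear. Axiom (L2) follows from the identity
\begin{equation}
\label{condinfo}
h(U) + h(U') - h(U + U') - h(U \cap U') = I(\alpha_U; \alpha_{U'} \mid \alpha_{U \cap U'} \vee \sP).
\end{equation}
If $U \subset V$, we may take $\alpha_U$ coarser than $\alpha_V$, and this gives (L3). The partition $\alpha_{V_s}$ is measurable for both $\alpha_V \vee \sP$ and $s\alpha_V \vee \sP$, so $h(V_s) \leq I(\alpha_V; s\alpha_V \mid \sP)$. Hence (L4) follows from Proposition \ref{relative}.

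We claim that the tight subspaces of any nonzero $V \in \sL$ form a distributive lattice. Their lattice is modular, so if it is not distributive it contains a diamond \cite{Gratzer}. That is, there are distinct tight subspaces $U_1, U_2, U_3$, any two of which have the same sum and the same intersection $U_0$. Choose simple functions $v_i$ representing elements of $U_i$, such that
$$v_1 + v_2 + v_3 = 0$$
and such that the class $\bar v_1$ is not in $U_0$. Let $\sG = \alpha_{U_0} \vee \sP$. On tight subspaces, $h$ is proportional to dimension, so \eqref{condinfo} shows that any two of the $v_i$ are conditionally independent given $\sG$. The three functions $v_i - \EE(v_i \mid \sG)$ are therefore pairwise orthogonal in $L^2$. Their sum is zero, so all three vanish. In particular $v_1$ is $\sG$-measurable, and
$$h(U_0 + \CC \bar v_1) = h(U_0) = t(V) \dim U_0 < t(V) \dim(U_0 + \CC \bar v_1).$$
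This contradicts the definition of $t(V)$, and the claim follows.

Now suppose that a nonzero $u \in Q(\sP)$ is killed by a nonzero element of $\CC\Gamma$. View $\Gamma$ as a tree, with an edge between $g$ and $sg$ for all $g \in \Gamma$ and $s \in S$. Choose a smallest finite subtree $T$ for which the family $(gu : g \in T)$ is linearly dependent, and let $V \neq 0$ be the span of this family. Removing a leaf of $T$ leaves an independent family. So $\dim V = |T| - 1$, and up to scaling there is just one nonzero $\psi \in \CC\Gamma$ supported in $T$ with $\psi u = 0$.

The support of $\psi$ cannot lie in $T \cap sT$. If it did, then $s^{-1}\psi$ would be a multiple of $\psi$, and $s$ would preserve a nonempty finite subset of $\Gamma$. Hence $(gu : g \in T \cap sT)$ is an independent family in $V \cap sV$. Counting the edges of $T$, we get
$$\sum_{s \in S} \dim V_s \geq \sum_{s \in S} |T \cap sT| = |T| - 1 = \dim V.$$
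Thus $\delta(V) \leq 0$.

By Proposition \ref{cycle}, a nontrivial element of $\Gamma$ preserves a nonzero subspace $J \subset V$. By Proposition \ref{finiteorder}, some $w \neq 1$ acts trivially on $J$. Let $v$ be a simple function representing a nonzero element of $J$. Since $wv - v$ is $\sP$-measurable, the function $v - \EE(v \mid \sP)$ is fixed by $w$. It is therefore $\sP$-measurable, and so is $v$. This contradicts the choice of $v$.
\end{proof}

\subsection{The Periodicity Theorem}

We will use Linnell's theorem \cite{Linnell}: if $G$ is a right orderable group, for instance a free group, then convolution by any nonzero element of $\CC G$ is injective on $\ell^2(G)$.

\begin{theorem}
\label{period}
Consider an action of $\Gamma$ which obeys the entropy inequality. Let $u$ be a simple function with $N$ values, and suppose that $\phi u$ is constant for some nonzero $\phi \in \CC\Gamma$. Then there are distinct $C_1,\ldots,C_k \in \sC$, with $k \leq N-1$, such that
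$$u = \EE(u) + u_1 + \cdots + u_k,$$
where $u_i$ is a nonconstant simple function fixed by a nontrivial element of $C_i$. The functions $u_1,\ldots,u_k$ are independent.
\end{theorem}
\begin{proof}
After subtracting a constant, we may assume that $\EE(u) = 0$, and then $\phi u = 0$. By Proposition \ref{torsionfree}, $u$ is $\sP$-measurable.

Write $L_0^2(\sP_C)$ for the functions of mean zero in $L^2(\sP_C)$. Proposition \ref{independent} gives the orthogonal (Hoeffding) decomposition
$$L^2(\sP) = \bigoplus_{A} L_A, \qquad L_A = \bigotimes_{C \in A} L_0^2(\sP_C),$$
where $A$ runs over the finite subsets of $\sC$. We have $gL_A = L_{gA}$. By \eqref{freeaction}, the sum of the $L_A$ with $|A| \geq 2$ is a multiple of the regular representation. The component of $u$ in this sum is killed by $\phi$, so it vanishes by Linnell's theorem. Therefore
$$u = \sum_{C \in \sC} u_C, \qquad u_C \in L_0^2(\sP_C),$$
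and the summands are independent.

The essential range of a sum of two independent functions contains the sum of their essential ranges. Also, a sum of $k$ subsets of $\CC$, each with at least two elements, has at least $k+1$ elements. It follows that every $u_C$ is simple, and that at most $N-1$ of them are nonzero.

It remains to prove that $u_C$ has finite $C$-orbit. Let $M_C$ be the space of simple functions in $L_0^2(\sP_C)$. It is a module over the principal ideal domain $\CC C$; let $M_C'$ be its quotient by its torsion submodule. Finitely generated submodules of $M_C'$ are free. If $R \subset \sC$ is a set of representatives for the conjugacy classes, then
$$\bigoplus_{C \in \sC} M_C' \cong \bigoplus_{C \in R} \CC\Gamma \otimes_{\CC C} M_C'.$$
So every element of this module lies in a free $\CC\Gamma$-submodule. Since $\CC\Gamma$ is a domain and $\phi u = 0$, the image of $u$ in this module is zero. Thus each $u_C$ is a torsion element of $M_C$, and its $C$-translates span a finite-dimensional space. Apply Proposition \ref{finiteorder} with the trivial $\sigma$-algebra. We obtain a nontrivial $w \in C$ for which $wu_C - u_C$ is constant. The constant is zero, since $w$ preserves the mean.
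\end{proof}

\begin{corollary}
\label{main}
A nonempty finite set $F \subset \Gamma$ is a Rokhlin set if and only if it is a tile contained in a coset of a cyclic subgroup. For any other $F$, there exists $\epsilon > 0$ such that the Bernoulli shift $[0,1]^\Gamma$ has no $(F,\epsilon)$-tower, and such that the random action on $n$ points has no $(F,\epsilon)$-tower with probability tending to $1$.
\end{corollary}
\begin{proof}
First suppose that $F$ is a tile in a coset of an infinite cyclic group $\langle w \rangle$. After a left translation, we may assume that $F \subset \langle w \rangle$, and then $F$ tiles $\langle w \rangle$. In an essentially free action, $w$ is aperiodic. So the classical Rokhlin lemma gives disjoint sets $B, wB, \ldots, w^{\ell-1}B$ filling as much of the space as we wish, with $\ell$ as large as we wish. Fix a tiling of $\langle w \rangle$. Its tiles $Fc$ which lie inside $\{1, w, \ldots, w^{\ell-1}\}$ cover all of this interval except for a number of elements bounded independently of $\ell$. The union of the corresponding sets $cB$ is the base of the required tower. Hence $F$ is a Rokhlin set.

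For the converse, consider the following property of $F$.
\begin{itemize}
\item[$(*)$] For every $j \geq 1$, there is an action which has an $(F,1/j)$-tower, and in which $\Delta(\alpha) \geq -1/j$ for all partitions $\alpha$ with at most $j$ cells.
\end{itemize}
If $(*)$ fails at $j$, then Propositions \ref{bernoulli} and \ref{random} give both assertions about missing towers, with $\epsilon = 1/j$. As the Bernoulli shift is essentially free, $F$ is then not a Rokhlin set. So it suffices to prove that $(*)$ forces $F$ to be a tile in a coset of a cyclic subgroup.

Let $B_j$ be the base of the $j$th tower in $(*)$. The equivariant map $x \mapsto (1_{gB_j}(x))_{g \in \Gamma}$ defines a shift-invariant probability measure $\nu_j$ on $\{0,1\}^\Gamma$. Let $\nu$ be the weak limit of a subsequence. Then $\Delta \geq 0$ on every clopen partition for $\nu$, so the action on $(\{0,1\}^\Gamma,\nu)$ obeys the entropy inequality. Moreover, the clopen set $B = \{ y : y_1 = 1 \}$ satisfies
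$$\sum_{g \in F} g \cdot 1_B = 1 \quad \nu\text{-almost everywhere.}$$
For almost every $y$, the sets $Fc$ with $cy \in B$ therefore partition $\Gamma$. So $F$ is a tile.

We may assume that $|F| \geq 2$. Then $\nu(B) = 1/|F|$, and $1_B$ takes exactly two values. Theorem \ref{period} applies with $N = 2$, and shows that $B \in \sP_C$ for a single $C \in \sC$. If $g$ and $g'$ are distinct elements of $F$, then $gB$ and $g'B$ are disjoint sets of positive measure, so they are not independent. They belong to $\sP_{gCg^{-1}}$ and $\sP_{g'Cg'^{-1}}$ respectively, so Proposition \ref{independent} forces $gCg^{-1} = g'Cg'^{-1}$. Since $C$ is its own normalizer, $g' \in gC$. Thus $F \subset gC$.
\end{proof}

The classification depends only on the subgroup generated by $F^{-1}F$. Indeed, a left translate of $F$ lies in that subgroup, and the restriction of a Bernoulli shift $[0,1]^G$ to a subgroup $\Gamma$ is isomorphic to $[0,1]^\Gamma$. So if $G$ is any countable group and $F^{-1}F$ generates a nonabelian free subgroup, then $F$ is not a Rokhlin set in $G$. In particular, the classification holds for free groups of countably infinite rank too.

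\end{document}
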